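# Sharp comparison of determinantal and independent sampling, with an application to Kriging

Claude

*Autonomous unpublished manuscript*

## Abstract

We study when an independent sample can be made to contain a determinantal one. We prove that a determinantal process, and more generally a strongly Rayleigh random set, is stochastically dominated by a product measure if and only if their void probabilities are ordered. The same criterion governs the domination of a determinantal process by a Poisson process. This settles a conjecture of Lyons on determinantal processes that are invariant under a countable group. The conjectured bounds, given by Fuglede–Kadison determinants, hold on every group. They are optimal for all kernels if and only if the group is amenable, and we identify the optimal bounds in every case. As an application, we bound the mean conditional covariance of Kriging at independent observation points, for an arbitrary continuous covariance function. For polynomially decaying spectra, this removes the logarithmic oversampling from the mean error of kernel quadrature.

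## 1 Introduction

Determinantal processes (Soshnikov, 2000; Lyons, 2003) are random sets whose correlation functions are the minors of a kernel $Q$. They describe spanning trees, fermions and eigenvalues of random matrices. Because their points repel each other, they also serve as designs for interpolation and numerical integration (Belhadji et al., 2020).

A basic question is how they compare with independent sampling. If a determinantal process can be coupled inside an independent sample, then every monotone estimate transfers from one to the other. One therefore looks for the smallest independent sample containing the process, and for the largest one contained in it.

For stationary processes on $\mathbb Z^d$, the answer is due to Lyons and Steif (2003). If $Q$ has Fourier symbol $f$, the process dominates the Bernoulli measure of parameter $p$ exactly when $p\le\exp\int\log f$. Their proof reveals the sites in lexicographic order and applies Szegő's theorem. Liggett and Steif (2006) obtained related criteria for certain positively dependent stationary measures.

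A general countable group has no such order, but the geometric mean has a natural extension, the Fuglede–Kadison determinant $\operatorname{Det}Q$. Lyons (2014, Conjecture 5.7) conjectured that, on every group, an invariant determinantal process dominates the Bernoulli measure of parameter $\operatorname{Det}Q$, that it is dominated by the one of parameter $1-\operatorname{Det}(I-Q)$, and that these bounds are optimal. The general comparison results that we know of are weaker. Monotonicity in the kernel (Lyons, 2003) gives the two ends of the spectrum of $Q$. In continuous space, Georgii and Yoo (2005) obtain domination by the Poisson process whose intensity is the diagonal of $Q(I-Q)^{-1}$.

The same gap appears in Kriging. The mean conditional covariance of a Gaussian process is explicit under determinantal sampling (Dereziński et al., 2020). Under independent sampling, the general guarantee of Bach (2017) requires a logarithmic oversampling factor, and the learning curves of Sollich and Halees (2002) are approximations.

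In this paper, we solve the comparison problem without any invariance assumption. Theorem 3.2 shows that domination by a product measure is decided by the void probabilities alone, and Theorem 3.3 is its Poisson counterpart. Theorem 3.5 then settles Lyons' conjecture: the domination statement is true, while the optimality statement characterizes amenability. Theorem 3.6 gives the application to Kriging. To the best of our knowledge, these four results are new.

The method shares the idea of adding one independent point with the analysis of Cross Validation in Bachoc (2018). There, the prediction point is regarded as one more independent observation point, and the remaining dependence is handled by cutting the domain into blocks. Here, Lemma A.1 removes one point from the dependent sample and gives its role to a new independent point, and Lemma A.2 cuts the domain into two blocks. Our main step is to alternate these operations without loss, by cutting exactly when a void inequality becomes an equality. This pattern of induction is that of the proof of Hall's theorem by Halmos and Vaughan (1950). The prediction point is treated as an additional observation point in Lemma A.4. No theorem of Bachoc (2018) is needed.

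Section 2 introduces the setting, Section 3 states the results, and Section 4 illustrates them on two examples. The proofs are in the appendix.

Two limitations should be kept in mind. We do not claim that our couplings are invariant under the group. Also, the Kriging bounds concern the mean of the conditional covariance operator, and not the mean of its norm.

## 2 Context

### 2.1 Presentation and notation for determinantal processes

Let $V$ be a countable set and let $Q$ be a positive contraction of $\ell^2(V)$, that is, a self-adjoint operator with $0\preceq Q\preceq I$. We write $Q_A$ for its compression to $A\subset V$. The determinantal process with kernel $Q$ is the random set $X$ such that $\mathbb P(A\subset X)=\det Q_A$ for all finite $A$. Its complement is determinantal with kernel $I-Q$.

More generally, let $D$ be a locally compact separable metric space with a Radon measure $\mu$. Let $Q$ be a positive contraction of $L^2(\mu)$ such that $Q_A=\mathbf 1_AQ\mathbf 1_A$ is trace class for every relatively compact Borel set $A$. The determinantal process with kernel $Q$ is characterized by
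$$
\mathbb E\prod_{x\in X}(1-\varphi(x))=\det\big(I-\sqrt\varphi\,Q\sqrt\varphi\big)\tag{1}
$$
for all compactly supported Borel functions $\varphi:D\to[0,1]$ (Soshnikov, 2000). In particular, $\mathbb P(X\cap A=\emptyset)=\det(I-Q_A)$. Such probabilities are called void probabilities.

When $V=\Gamma$ is a countable group with identity $e$, we call $Q$ equivariant if $Q(gx,gy)=Q(x,y)$ for all $g,x,y$. Its Fuglede–Kadison determinant is
$$
\operatorname{Det}Q=\exp\big((\log Q)(e,e)\big)\in[0,1].
$$
Diagonal entries of $\log Q$ are defined by the spectral theorem and may equal $-\infty$.

### 2.2 Independent sampling and stochastic domination

For $p\in[0,1]^V$, the random set $B_p$ contains each $i\in V$ independently with probability $p_i$. For a Radon measure $\rho$ on $D$, we let $\Pi_\rho$ be the Poisson process with intensity $\rho$.

We write $X\preccurlyeq X'$ if there is a coupling in which $X\subset X'$, points being counted with multiplicity. On a finite set, this is equivalent to $\mathbb Ef(X)\le\mathbb Ef(X')$ for all increasing $f$ (Strassen, 1965).

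### 2.3 Kriging with random observation points

For Kriging, we take $D$ compact and $\mu$ a probability measure. Let $Y$ be a centered Gaussian process with continuous covariance function $K$. The integral operator $T$ of $K$ on $L^2(\mu)$, assumed non-zero, has positive eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ and orthonormal eigenfunctions $e_k$.

A design is a finite random family $S=(x_1,\dots,x_n)$ of points, independent of $Y$. We observe $Y(x_i)+\epsilon_i$, where the $\epsilon_i$ are independent $\mathcal N(0,\delta)$ errors and $\delta\ge0$. Let $C_S$ be the integral operator whose kernel is the conditional covariance of $Y$ given the design and the observations.

Given $S$, the mean integrated square prediction error is $\operatorname{Tr}C_S$, and the conditional variance of $\int gY\,d\mu$ is $\langle g,C_Sg\rangle$. When $\delta=0$, the latter is also the squared worst-case error of the best quadrature rule with nodes $S$ for $f\mapsto\int gf\,d\mu$, over the unit ball of the reproducing kernel Hilbert space of $K$.

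## 3 Comparison results

### 3.1 Technical assumption

A random subset $X$ of a finite set $V$ is negatively associated if $\operatorname{cov}(f(X),g(X))\le0$ whenever $f$ and $g$ are increasing and depend on disjoint sets of sites. For $h\in[0,1]^V$, tilting by $h$ means multiplying $\mathbb P(X=S)$ by $\prod_{i\in S}h_i$ and normalizing, provided that the total mass is positive.

**Condition 3.1.** *Every tilt of every finite marginal of $X$ is negatively associated.*

This condition is preserved by taking marginals and by tilting. It is also preserved by conditioning on $X\cap A=\emptyset$, which is the tilt by $h=\mathbf 1_{V\setminus A}$.

A law on the subsets of a finite set is strongly Rayleigh if its generating polynomial does not vanish when all the variables lie in the open upper half-plane. Borcea et al. (2009) prove that these laws are negatively associated, that they are stable under marginals, conditioning and tilting, and that they include the determinantal laws of positive contractions. Hence all of them satisfy Condition 3.1.

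### 3.2 Bernoulli and Poisson domination

The following theorem is our main result.

**Theorem 3.2.** *Let $V$ be countable, let $X\subset V$ satisfy Condition 3.1, and let $p\in[0,1]^V$. Then $X\preccurlyeq B_p$ if and only if*
$$
\mathbb P(X\cap A=\emptyset)\ \ge\ \prod_{i\in A}(1-p_i)\qquad\text{for all finite }A\subset V.\tag{2}
$$
*In particular, if $X$ is determinantal with kernel $Q$, then $B_p\preccurlyeq X$ if and only if $\det Q_A\ge\prod_{i\in A}p_i$ for all finite $A$.*

Some negative dependence is necessary. If $X$ equals $\{1,2\}$ with probability $a$ and is empty otherwise, then (2) holds with $p_1=p_2=a$, whereas domination requires $p_1p_2\ge a$.

**Theorem 3.3.** *Let $X$ be a determinantal process on $D$ with kernel $Q$, and let $\rho$ be a Radon measure. Then $X\preccurlyeq\Pi_\rho$ if and only if $\det(I-Q_A)\ge e^{-\rho(A)}$ for every relatively compact Borel set $A$.*

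These criteria lead to explicit parameters.

**Corollary 3.4.** *Let $X$ be determinantal with kernel $Q$.*

*(i) On a countable set, $B_p\preccurlyeq X\preccurlyeq B_{p'}$, where $p_i=\exp((\log Q)(i,i))$ and $1-p_i'=\exp((\log(I-Q))(i,i))$.*

*(ii) On $D$, we have $X\preccurlyeq\Pi_\rho$ for $\rho(A)=-\operatorname{Tr}(\mathbf 1_A\log(I-Q)\mathbf 1_A)$, provided that this measure is locally finite.*

*(iii) Let $Q$ be the convolution operator on $\mathbb R^d$ with kernel $\int f(\xi)e^{2\pi i\xi\cdot(x-y)}d\xi$, where $f:\mathbb R^d\to[0,1]$ is integrable. Then $X$ is dominated by the homogeneous Poisson process of rate $r$ if and only if $r\ge-\int\log(1-f)$.*

Since $-\log(1-u)<u/(1-u)$ on $(0,1)$, part (ii) improves the bound of Georgii and Yoo (2005). Part (iii) is the continuous analogue of the theorem of Lyons and Steif (2003).

### 3.3 Invariant processes

Let $Q$ be an equivariant positive contraction of $\ell^2(\Gamma)$, with determinantal process $X$. Let $p_-$ be the largest constant $p$ such that $B_p\preccurlyeq X$, and let $p_+$ be the smallest one such that $X\preccurlyeq B_p$. Let $\Gamma_Q$ be the subgroup generated by $\{g:Q(e,g)\ne0\}$.

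**Theorem 3.5.** *For every countable group $\Gamma$, with infima taken over the non-empty finite sets $A\subset\Gamma$,*
$$
p_-=\inf_A(\det Q_A)^{1/|A|}\ge\operatorname{Det}Q,\qquad 1-p_+=\inf_A\big(\det(I-Q_A)\big)^{1/|A|}\ge\operatorname{Det}(I-Q).\tag{3}
$$
*If $\Gamma_Q$ is amenable, both inequalities are equalities. If $\Gamma_Q$ is not amenable, each inequality is strict whenever its right-hand side is positive. Consequently, the Fuglede–Kadison bounds are optimal for all $Q$ if and only if $\Gamma$ is amenable.*

On an amenable group, the identity $\inf_A(\det Q_A)^{1/|A|}=\operatorname{Det}Q$ is due to Li and Thom (2014). We include a short proof of it, because the same computation gives the strict inequality in the non-amenable case.

### 3.4 Kriging

We use the setting of Section 2.3. For $\kappa>0$, define
$$
\rho_\kappa(x)=\frac\delta\kappa+\sum_k\log\Big(1+\frac{\lambda_k}\kappa\Big)e_k(x)^2,\qquad m(\kappa)=\int\rho_\kappa\,d\mu=\frac\delta\kappa+\log\det\Big(I+\frac T\kappa\Big).
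$$

**Theorem 3.6.** *If $S$ is a Poisson process with intensity $\rho_\kappa\,d\mu$, then*
$$
\mathbb E\,C_S\preceq\kappa T(T+\kappa I)^{-1}.\tag{4}
$$
*If $S$ consists of $n\ge m(\kappa)$ independent points with density $\rho_\kappa/m(\kappa)$ with respect to $\mu$, then (4) holds with its right-hand side multiplied by $2$. In that case,*
$$
\mathbb E\langle g,C_Sg\rangle\le2\kappa\|g\|^2\quad\text{for all }g\in L^2(\mu),\qquad\mathbb E\operatorname{Tr}C_S\le2n\kappa .
$$

Suppose that $\mu$ and $K$ are invariant under a transitive group of homeomorphisms, as for stationary kernels on a torus or isotropic kernels on a sphere. Then $\rho_\kappa$ is constant, so the points are simply drawn from $\mu$. The trace of the right-hand side of (4), as a function of $m(\kappa)$, is the "upper continuous" approximation of Sollich and Halees (2002). For these kernels and a Poisson sample size, that approximation is therefore a rigorous upper bound.

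The next proposition shows how far the sample size $m(\kappa)$ could be reduced.

**Proposition 3.7.** *(i) Every design satisfying (4) has mean size at least $d(\kappa)=\sum_k\lambda_k/(\lambda_k+\kappa)$.*

*(ii) Let $\delta=0$. For every finite spectrum, there is a covariance function with this spectrum for which every Poisson design satisfying (4) has mean size at least $m(\kappa)$.*

For $\lambda_k=k^{-\alpha}$ with $\alpha>1$, and $\delta=0$, the ratio $m(\kappa)/d(\kappa)$ tends to $\alpha$ as $\kappa\to0$. Thus independence costs only a constant factor in sample size.

**Corollary 3.8.** *Let $\delta=0$ and $\lambda_k\le a\,k^{-\alpha}\log^\beta(k+1)$, with $\alpha>1$ and $\beta\ge0$. There is $b=b(a,\alpha,\beta)$ such that Theorem 3.6 applies to $n$ independent points with $\kappa=b\,n^{-\alpha}\log^\beta(n+1)$. Conversely, every design of at most $n$ points satisfies $\|\mathbb EC_S\|\ge\lambda_{2n}/2$ and $\mathbb E\operatorname{Tr}C_S\ge n\lambda_{2n}$.*

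Hence independent points attain the optimal order for both criteria when the eigenvalue bound is sharp. Bach (2017) uses a number of points of order $d(\kappa)\log d(\kappa)$, for a guarantee that holds with high probability and simultaneously for all $g$. Rates without this logarithm were obtained for determinantal designs by Belhadji et al. (2020), and for independent points in isotropic Sobolev spaces by Krieg and Sonnleitner (2024). Krieg (2019) obtained such rates for randomized $L^2$ approximation by a multilevel algorithm.

As an example, the periodic Sobolev space of mixed smoothness $s>1/2$ on $[0,1]^d$ has $\alpha=2s$ and $\beta=2s(d-1)$. With uniform independent nodes and optimal weights, the root mean square worst-case integration error is thus $O(n^{-s}\log^{s(d-1)}n)$. The least squares bound of Krieg and Ullrich (2021) gives $O(n^{-s}\log^{sd}n)$.

## 4 Two explicit examples

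We first illustrate Theorem 3.5 on the free group with two generators. Its Cayley graph is the 4-regular tree, with adjacency operator $J$. For $0\le r\le1/5$, let $R(x,y)=r^{\operatorname{dist}(x,y)}$. This is the covariance of the Gaussian autoregression $Z_x=rZ_{\operatorname{parent}(x)}+\sqrt{1-r^2}\,\xi_x$, started from a standard Gaussian root. The row sums of $R$ equal $(1+r)/(1-3r)\le3$, so $Q=R/3$ is a positive contraction.

List a finite set $A$ by increasing distance from the root. The successive conditional variances of $Z$ are at least $1-r^2$. When $A$ is a ball, they equal $1-r^2$ except at the root. Hence (3) gives $p_-=(1-r^2)/3$.

Next, $M_r=(1+3r^2)I-rJ$ satisfies $M_rR=(1-r^2)I$, so that
$$
\frac{d}{dr}(\log M_r)(e,e)=\frac{((6rI-J)R)(e,e)}{1-r^2}=\frac{2r}{1-r^2}.
$$
Thus $\operatorname{Det}M_r=(1-r^2)^{-1}$ and $\operatorname{Det}Q=(1-r^2)^2/3$. For $r=1/5$, the optimal parameter is $0.32$, while the conjectured one is $0.3072$.

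We now illustrate Theorem 3.6. Take $\delta=0$ and the stationary process on the circle of length one with eigenvalues $(1+4\pi^2j^2)^{-1}$, $j\in\mathbb Z$. Here $m(\kappa)\sim\kappa^{-1/2}$. Between two consecutive observations at a small distance $\ell$, the conditional process is asymptotically a Brownian bridge. It contributes $\ell^2/6$ to the integrated square prediction error and $\ell^3/12$ to the variance of $\int Y$. The leading terms, for mean sample size $n\to\infty$, are as follows.

| | Integrated square prediction error | Conditional variance of $\int Y$ |
|---|---|---|
| Regular grid | $1/(6n)$ | $1/(12n^2)$ |
| Poisson design | $1/(3n)$ | $1/(2n^2)$ |
| Bound (4) | $1/(2n)$ | $1/n^2$ |

The bound uses only the spectrum, and it is within a factor of two of the true Poisson values.

## 5 Discussion

Stochastic domination involves all increasing events. Theorems 3.2 and 3.3 show that, when a determinantal process is compared with an independent one, only the events of hitting a given set need to be checked. The logarithm of the kernel then provides an explicit admissible parameter. On a group, the loss in using this parameter is a boundary term, which is why amenability decides its optimality.

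Two questions remain. First, on an amenable group our couplings can be made invariant by averaging. On a general group, we do not know the best parameter for which an invariant monotone coupling exists. Lyons and Thom (2016) study such couplings on sofic groups. Second, the density $\rho_\kappa/m(\kappa)$ depends on the eigenfunctions, and it would be useful to quantify the effect of approximating it from a preliminary sample.

## A Proofs

### A.1 Notation

For a random set $X$, we write $v(A)=\mathbb P(X\cap A=\emptyset)$. We set $q_i=1-p_i$ and $q^A=\prod_{i\in A}q_i$, so that (2) reads $v(A)\ge q^A$. For a vector $x$, we set $x(A)=\sum_{i\in A}x_i$. The Hilbert–Schmidt norm is $\|\cdot\|_2$. In Lemmas A.1 to A.3, the set $V$ is finite and $X$ satisfies Condition 3.1.

### A.2 Proofs for Bernoulli and Poisson domination

**Lemma A.1 (exchange of one point).** *Let $i\in V$ with $v(\{i\})>0$, and let $h\in[0,1]$. Let $X^h$ be the tilt of $X$ by $h$ at $i$ and by $1$ elsewhere, and put*
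$$
z(h)=\mathbb P(i\notin X)+h\,\mathbb P(i\in X).
$$
*Let $\xi$ be independent of $X^h$, equal to $\{i\}$ with probability $1-z(h)$ and empty otherwise. Then $X\preccurlyeq X^h\cup\xi$.*

*Proof.* We may assume that $\mathbb P(i\in X)>0$. Let $f$ be increasing and let $f_i(S)=f(S\cup\{i\})$. The function $f_i$ is increasing and does not depend on site $i$. By negative association,
$$
\mathbb E(f_i(X)\mid i\in X)\le\mathbb E(f_i(X)\mid i\notin X).
$$
The law of $X^h$ is a mixture of these two conditional laws. Therefore $\mathbb E(f(X)\mid i\in X)\le\mathbb Ef_i(X^h)$.

Since $1=h^{\mathbf 1_{i\in S}}+(1-h)\mathbf 1_{i\in S}$ and $1-z(h)=(1-h)\mathbb P(i\in X)$, we obtain
$$
\begin{aligned}
\mathbb Ef(X)&=z(h)\,\mathbb Ef(X^h)+(1-z(h))\,\mathbb E(f(X)\mid i\in X)\\
&\le z(h)\,\mathbb Ef(X^h)+(1-z(h))\,\mathbb Ef_i(X^h)=\mathbb Ef(X^h\cup\xi).\qquad\square
\end{aligned}
$$

**Lemma A.2 (two blocks).** *Let $A\subset V$ with $v(A)>0$. Let $X'$ be independent of $X$ and distributed as $X$ given $X\cap A=\emptyset$. Then $X\preccurlyeq(X\cap A)\cup X'$.*

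*Proof.* Fix $S\subset A$ with $\mathbb P(X\cap A=S)>0$, and an increasing function $g$ of $X\setminus A$. Let $\mathbb P_S$ be the law of $X$ given $X\cap(A\setminus S)=\emptyset$, which is negatively associated. The event $\{S\subset X\}$ is increasing, the event $\{S\cap X=\emptyset\}$ is decreasing, and both depend only on sites of $A$. Hence
$$
\mathbb E(g\mid X\cap A=S)=\mathbb E_S(g\mid S\subset X)\le\mathbb E_Sg\le\mathbb E_S(g\mid S\cap X=\emptyset)=\mathbb Eg(X').
$$
For an increasing $f$, apply this to $g(U)=f(S\cup U)$ and average over $S$. $\square$

*Proof of Theorem 3.2.* Condition (2) is necessary because void events are decreasing. For sufficiency, we may assume that $V$ is finite, since monotone couplings of the finite marginals have a weakly convergent subsequence. Sites with $q_i=0$ always belong to $B_p$ and can be discarded. So we assume that all $q_i$ are positive, and then all $v(A)$ are positive.

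We argue by induction on $|V|$, the empty case being trivial.

*Step 1: suppose that $v(A)=q^A$ for some $A$ with $\emptyset\ne A\ne V$.* The marginal $X\cap A$ satisfies (2), so $X\cap A\preccurlyeq B_p\cap A$ by induction. With $X'$ as in Lemma A.2, we have, for $U\subset V\setminus A$,
$$
\mathbb P(X'\cap U=\emptyset)=\frac{v(A\cup U)}{v(A)}\ge\frac{q^{A\cup U}}{q^A}=q^U .
$$
Hence $X'\preccurlyeq B_p\setminus A$, again by induction. Taking these two couplings independent and applying Lemma A.2 gives $X\preccurlyeq B_p$.

*Step 2: the general case.* Fix $i\in V$. For $h\in[0,1]$, let $q(h)$ be obtained from $q$ by replacing $q_i$ with $q_i/z(h)$. This number is at most $1$, because $q_i\le v(\{i\})=z(0)\le z(h)$. Let $p(h)=1-q(h)$, and let $v_h$ denote the void probabilities of $X^h$.

If $i\in A$, then for every $h$,
$$
v_h(A)=\frac{v(A)}{z(h)}\ge\frac{q^A}{z(h)}=q(h)^A.\tag{5}
$$
The set of $h$ for which the pair $(X^h,p(h))$ satisfies (2) is closed and contains $1$. Let $h_0$ be its minimum. We claim that $X^{h_0}\preccurlyeq B_{p(h_0)}$.

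If $h_0=0$, then $X^{h_0}$ never contains $i$, and the claim follows from the induction hypothesis on $V\setminus\{i\}$.

If $h_0>0$, then (2) fails for every $h<h_0$. By (5), it can fail only for non-empty sets $A$ that do not contain $i$. There are finitely many of these, so by continuity one of them satisfies $v_{h_0}(A)=q(h_0)^A$. The claim then follows from Step 1, applied to $(X^{h_0},p(h_0))$.

Lemma A.1 now gives
$$
X\preccurlyeq X^{h_0}\cup\xi\preccurlyeq B_{p(h_0)}\cup\xi,
$$
with $\xi$ independent of the other set. The last union has independent sites, and it misses $i$ with probability $(q_i/z(h_0))\,z(h_0)=q_i$. It is therefore distributed as $B_p$. This completes the induction.

The final assertion of the theorem follows by applying the first one to $V\setminus X$. $\square$

**Lemma A.3.** *Let $I_1,\dots,I_m$ be a partition of $V$, and write $I_J=\bigcup_{j\in J}I_j$. Let $r\in[0,\infty)^m$ satisfy $v(I_J)\ge e^{-r(J)}$ for all $J\subset\{1,\dots,m\}$. Then the vector $(|X\cap I_j|)_j$ is stochastically dominated by a vector of independent Poisson variables with means $r_j$.*

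*Proof.* The function $F=-\log v$ is finite and non-decreasing, and $F(\emptyset)=0$. Negative association of $X$ given $X\cap A\cap U=\emptyset$ shows that $v(A\cup U)\,v(A\cap U)\le v(A)\,v(U)$. So $F$ is supermodular.

A greedy vector of $F$ is obtained by ordering the sites and giving each site the increment of $F$ caused by adding it. We use the following theorem of Edmonds (1970) and Shapley (1971). For a supermodular function $F$ with $F(\emptyset)=0$, a vector $x$ satisfies $x(A)\ge F(A)$ for all $A$ if and only if it is coordinatewise at least a convex combination of greedy vectors.

Apply this to the supermodular function $G(J)=F(I_J)$ and to the vector $r$. Each greedy vector of $G$ is the vector of block sums of a greedy vector of $F$, as is seen by ordering the sites block after block. Taking the same convex combination yields $x\ge0$ with $x(I_j)\le r_j$ for all $j$ and $x(A)\ge F(A)$ for all $A$.

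Theorem 3.2 gives $X\preccurlyeq B_p$ with $p_i=1-e^{-x_i}$. Finally, $B_p$ can be realized as $\{i:N_i\ge1\}$ for independent Poisson variables $N_i$ with means $x_i$, and then $|B_p\cap I_j|\le\sum_{i\in I_j}N_i$. $\square$

*Proof of Theorem 3.3.* Only sufficiency needs a proof. We use the transference argument of Goldman (2010) and Lyons (2014).

Let $A_1,\dots,A_m$ be disjoint relatively compact Borel sets. Choose an orthonormal basis of each $L^2(A_j,\mu)$, indexed by a countable set $I_j$. The matrix of $Q$ in the union of these bases defines a determinantal process $\tilde X$ on $\bigcup_jI_j$. Applying (1) to functions that are constant on each block shows that $(|\tilde X\cap I_j|)_j$ and $(|X\cap A_j|)_j$ have the same generating function, and hence the same law.

Replacing the $I_j$ by finite subsets can only increase the void probabilities of unions of blocks. So Lemma A.3 applies to these finite subsets, with $r_j=\rho(A_j)$. Letting them increase to the $I_j$, we find that $(|X\cap A_j|)_j$ is stochastically dominated by $(\Pi_\rho(A_j))_j$.

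Now take compact sets $D_k$ whose interiors increase to $D$, and partition $D_k$ into finitely many Borel cells of diameter at most $1/k$. In both processes, delete the points outside $D_k$ and move every other point to a fixed representative of its cell. By the preceding paragraph, the two discretized processes admit a monotone coupling. As $k\to\infty$, they converge in law to $X$ and $\Pi_\rho$ for the vague topology. The couplings are therefore tight. Any limit is monotone, because the order on Radon measures is vaguely closed. $\square$

*Proof of Corollary 3.4.* Lemma A.5 below gives $\log\det Q_A\ge\sum_{i\in A}(\log Q)(i,i)$, and the same inequality for $I-Q$. Part (i) follows from Theorem 3.2.

For (ii), apply Lemma A.5 to $I-Q$ and to finite rank projections increasing to $\mathbf 1_A$. The corresponding compressions of $Q$ converge to $Q_A$ in trace norm. We obtain $\det(I-Q_A)\ge e^{-\rho(A)}$, and Theorem 3.3 applies.

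In (iii), we have $\rho(A)=-|A|\int\log(1-f)$, which proves sufficiency. Conversely, let $A$ be a cube of growing volume and let $P=\mathbf 1_A$. Then $\|PQ^j\|_2^2\le|A|\int f$ for $j\ge1$. Moreover $\|(I-P)QP\|_2^2=o(|A|)$, because the convolution kernel is square integrable. The identity
$$
PQ^kP-(PQP)^k=\sum_{j=1}^{k-1}PQ^j(I-P)QP\,(PQP)^{k-1-j}
$$
then shows that $\operatorname{Tr}(Q_A^k)/|A|\to\int f^k$. Domination implies
$$
r\ge-\frac{\log\det(I-Q_A)}{|A|}=\sum_{k\ge1}\frac{\operatorname{Tr}(Q_A^k)}{k|A|},
$$
and Fatou's lemma gives $r\ge-\int\log(1-f)$. $\square$

### A.3 Proofs for invariant processes

*Proof of Theorem 3.5.* Since $\Gamma_{I-Q}=\Gamma_Q$, it is enough to treat $p_-$. Theorem 3.2 gives $p_-=\inf_A(\det Q_A)^{1/|A|}$.

For a non-empty finite set $A$, let $P=\mathbf 1_A$ and
$$
\beta(A)=\frac{\|(I-P)QP\|_2^2}{|A|}=\sum_{g\in\Gamma}|Q(e,g)|^2\,\frac{|Ag\setminus A|}{|A|}.
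$$
Functions of $Q$ are equivariant and so have constant diagonal. Lemma A.5 therefore gives, for every $\eta>0$,
$$
\log\operatorname{Det}Q+\frac{\beta(A)}2\ \le\ \frac{\log\det Q_A}{|A|}\ \le\ (\log(Q+\eta I))(e,e)+\frac{\beta(A)}{2\eta^2}.\tag{6}
$$
The first inequality proves (3).

Suppose that $\Gamma_Q$ is amenable. Along a Følner sequence of $\Gamma_Q$, we have $\beta(A)\to0$ by dominated convergence, since $\sum_g|Q(e,g)|^2\le1$. Hence $\log p_-\le(\log(Q+\eta I))(e,e)$. Letting $\eta\downarrow0$ gives $p_-=\operatorname{Det}Q$.

Suppose that $\Gamma_Q$ is not amenable. An increasing union of amenable groups is amenable. So some finite set $W\subset\{g:Q(e,g)\ne0\}$ generates a non-amenable subgroup $H$. By Følner's criterion, there is $c>0$ such that
$$
\sum_{g\in W}|Ag\setminus A|\ge c|A|
$$
for all finite $A\subset H$. Summing over the left cosets of $H$ extends this to all finite $A\subset\Gamma$. Hence $\beta_0=\inf_A\beta(A)$ is positive, and (6) gives $p_-\ge e^{\beta_0/2}\operatorname{Det}Q$.

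For the last assertion, subgroups of an amenable group are amenable. If $\Gamma$ is not amenable, choose a finite symmetric set $W\not\ni e$ that generates a non-amenable subgroup, and let
$$
Q(x,y)=\tfrac12\mathbf 1_{x=y}+\tfrac1{4|W|}\mathbf 1_{x^{-1}y\in W}.
$$
The spectrum of $Q$ lies in $[1/4,3/4]$, so both inequalities in (3) are strict. $\square$

### A.4 Proofs for Kriging

The next identity is known in several forms (Dereziński et al., 2020; see also Belhadji et al., 2020). We give a proof in our setting.

**Lemma A.4.** *Let $X$ be determinantal with kernel $Q=T(T+\kappa I)^{-1}$. Let $S$ be the superposition of $X$ and an independent Poisson process with intensity $(\delta/\kappa)\mu$. Then $\mathbb EC_S=\kappa T(T+\kappa I)^{-1}$.*

*Proof.* For $x=(x_1,\dots,x_n)$, let $K_x=(K(x_i,x_j))_{i,j}$. Since $Q(I-Q)^{-1}=T/\kappa$, the Janossy densities of $X$ are $\kappa^{-n}\det K_x/\det(I+T/\kappa)$. We also have
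$$
\det(K_x+\delta I)=\sum_{J\subset\{1,\dots,n\}}\delta^{n-|J|}\det K_{x_J}.
$$
It follows that, for every bounded measurable function $f$ of the design,
$$
\mathbb Ef(S)=\frac{e^{-\delta/\kappa}}{\det(I+T/\kappa)}\sum_{n\ge0}\frac{\kappa^{-n}}{n!}\int f(x)\det(K_x+\delta I)\,d\mu^n(x).\tag{7}
$$

Let $k_x(t,t')$ be the conditional covariance. By the Schur complement formula,
$$
k_x(t,t')\det(K_x+\delta I)=\det\begin{pmatrix}K(t,t')&K(t,x)\\K(x,t')&K_x+\delta I\end{pmatrix}.\tag{8}
$$
If $K_x+\delta I$ is singular, both sides vanish by positive semi-definiteness. In (8), the prediction point has become an additional observation point.

Insert (8) into (7) and expand the determinant in powers of $\delta$. Summing these powers produces a factor $e^{\delta/\kappa}$, and leaves
$$
\mathbb E\,k_S(t,t')=\frac1{\det(I+T/\kappa)}\sum_{n\ge0}\frac{\kappa^{-n}}{n!}\int\det\begin{pmatrix}K(t,t')&K(t,x)\\K(x,t')&K_x\end{pmatrix}d\mu^n(x).
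$$
The series is Fredholm's first minor, and all the sums converge absolutely by Hadamard's inequality. By Fredholm's resolvent formula, the right-hand side is the kernel of $T(I+T/\kappa)^{-1}$. $\square$

*Proof of Theorem 3.6.* For the kernel $Q$ of Lemma A.4, we have $-\log(I-Q)=\log(I+T/\kappa)$. By Corollary 3.4(ii) and superposition, the design of that lemma is dominated by the Poisson process with intensity $\rho_\kappa\,d\mu$. Additional observations decrease the conditional covariance operator. This proves (4).

Now let $x_1,x_2,\dots$ be independent with density $\rho_\kappa/m(\kappa)$, and let $C_j$ correspond to the first $j$ points. Let $N$ be an independent Poisson variable with mean $m(\kappa)\le n$. Then $\mathbb P(N\le n)\ge1/2$, since a Poisson variable with integer mean $n$ has median $n$. Therefore
$$
\tfrac12\,\mathbb EC_n\preceq\mathbb E(C_n\mathbf 1_{N\le n})\preceq\mathbb E(C_N\mathbf 1_{N\le n})\preceq\mathbb EC_N\preceq\kappa T(T+\kappa I)^{-1}.
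$$
The last operator has norm at most $\kappa$. Its trace is $\kappa d(\kappa)\le\kappa m(\kappa)\le n\kappa$, because $u/(1+u)\le\log(1+u)$. $\square$

*Proof of Proposition 3.7.* The variables $\lambda_k^{-1/2}\int Ye_k\,d\mu$ are orthonormal, and the observations span a space of dimension at most $|S|$. Summing the squared norms of the projections on this space gives
$$
\sum_k\Big(1-\frac{\langle e_k,C_Se_k\rangle}{\lambda_k}\Big)\le|S|,\tag{9}
$$
where all the terms are non-negative. Taking means and using (4) proves (i).

For (ii), let $\mu$ be uniform on $\{1,\dots,r\}$ and let $K(k,l)=r\lambda_k\mathbf 1_{k=l}$. For a Poisson design with intensity $\rho$, the operator $\mathbb EC_S$ is diagonal, with entries $\lambda_ke^{-\rho(\{k\})}$. So (4) forces $\rho(\{k\})\ge\log(1+\lambda_k/\kappa)$ for every $k$. $\square$

*Proof of Corollary 3.8.* Fix $\alpha'\in(1,\alpha)$ and let $\psi(u)=\max(u^{-\alpha},u^{-\alpha'})$. For $k\ge n$, we have $\log(k+1)/\log(n+1)\le1+2\log(k/n)$. Hence $\lambda_k/\kappa\le(c/b)\,\psi(k/n)$ for all $k$, where $c=c(a,\alpha,\beta)$. Since $\psi$ is decreasing,
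$$
m(\kappa)\le n\int_0^\infty\log\big(1+(c/b)\psi(u)\big)\,du .
$$
By dominated convergence, the integral is at most $1$ when $b$ is large enough.

For the converse, we may assume that $\lambda_{2n}>0$. Then (9) gives $\sum_{k\le2n}\mathbb E\langle e_k,C_Se_k\rangle/\lambda_k\ge n$, which implies both lower bounds. $\square$

### A.5 Technical result

The following lemma is Jensen's inequality for the logarithm, with two-sided control of the remainder.

**Lemma A.5.** *Let $Q$ be a positive contraction of a Hilbert space and let $P$ be an orthogonal projection of finite rank. Let $Q_P$ be the compression of $Q$ to the range of $P$, and let $b=(I-P)QP$. Then, for every $\eta>0$,*
$$
\operatorname{Tr}(P\log Q\,P)+\tfrac12\|b\|_2^2\ \le\ \log\det Q_P\ \le\ \operatorname{Tr}(P\log(Q+\eta I)P)+\frac{\|b\|_2^2}{2\eta^2}.
$$

*Proof.* For $t>0$, let $a$ and $c$ be the compressions of $Q+tI$ to the ranges of $P$ and $I-P$. Let $g$ be the compression of $(Q+tI)^{-1}$ to the range of $P$. The Schur complement formula gives $g=(a-w)^{-1}$, where $w=b^*c^{-1}b\succeq0$. Consequently,
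$$
g-a^{-1}=a^{-1}wg\qquad\text{and}\qquad g-a^{-1}\succeq a^{-1}wa^{-1}.
$$
The spectra of $a^{-1}$, $c^{-1}$ and $g$ lie in $[(1+t)^{-1},t^{-1}]$. Therefore
$$
(1+t)^{-3}\|b\|_2^2\le\operatorname{Tr}(g-a^{-1})\le t^{-3}\|b\|_2^2.\tag{10}
$$

We now use the representation
$$
\log u=\int_0^\infty\Big(\frac1{1+t}-\frac1{u+t}\Big)dt .
$$
For $u\in[0,1]$, the integrand is non-positive, so the integral is well defined in $[-\infty,0]$. Integrating the first inequality of (10) over $(0,\infty)$ gives the lower bound. Integrating the second one over $(\eta,\infty)$ gives the upper bound for $\log\det(Q_P+\eta I)$, which is at least $\log\det Q_P$. $\square$
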